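\documentclass[a4paper,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Sone}{\mathbb{S}^1}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Fill}{FillArea}
\DeclareMathOperator{\trace}{tr}
\DeclareMathOperator{\CAT}{CAT}

\title{A Cartan--Hadamard theorem for Dehn functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Euclidean isoperimetric inequality for curves propagates from a bounded range of scales to all larger scales. Let $X$ be a complete metric space in which Lipschitz curves bound Sobolev discs. If its Dehn function, taken with respect to the inscribed Riemannian area, is at most $r^2/4\pi$ on a single interval $[r_0,4r_0]$, then it grows at most quadratically. If it is at most $(1-\varepsilon)r^2/4\pi$ on this interval, then it grows at most linearly, with a constant of the optimal order $r_0/\sqrt{\varepsilon}$. For length spaces and long intervals, the isoperimetric inequality of the Euclidean or the hyperbolic plane propagates with an arbitrarily small loss, and an example shows that some loss is unavoidable. As applications, we obtain a local and effective form of the sharp Gromov--Wenger criterion for hyperbolicity and a coarse local-to-global principle for non-positive curvature.
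\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Background}
The Cartan--Hadamard theorem turns an upper curvature bound at arbitrarily small scales into a global one. In large scale geometry the small scales carry no information, and one needs theorems whose hypothesis concerns only a bounded range of scales. For negative curvature such theorems go back to Gromov \cite[Section 6.8]{Gro87}, and they have become a basic tool in the study of hyperbolic and random groups; see e.g.\ \cite{Bow91,Pap96,Oll07,DG08}. They assume that the space is already thin, with a wide margin, at the scale in question. The margin absorbs the errors made in passing from one scale to the next. For non-positive curvature there is no such margin, and we know of no corresponding theorem.

The Dehn function $\delta_X(r)$, which measures the area needed to fill closed curves of length at most $r$ by discs, locates the borderline precisely. Lytchak and Wenger \cite{LW18} proved that a proper length space is $\CAT(0)$ if and only if $\delta_X(r)\le r^2/4\pi$ for all $r$. Stadler and Wenger \cite{SW25} removed the properness assumption and proved a local version, in which the inequality is assumed for all $r\in(0,r_0)$. At the other end, Wenger \cite{Wen08} showed that a geodesic space with $\limsup_{r\to\infty}\delta_X(r)/r^2<1/4\pi$ is Gromov hyperbolic, which is the sharp form of a criterion of Gromov. Recently, Ikonen and Wenger \cite{IW26} established the stability of Dehn functions under ultralimits and derived versions of both results from it.

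These sharp theorems rest on blow-up or blow-down arguments, and they need the inequality on a range of scales that reaches $0$ or $\infty$. In this paper we prove that a bounded range suffices. We also reach the borderline itself, where the conclusion is a quadratic isoperimetric inequality.

\subsection{From a band of scales to all larger scales}
Let $X$ be a complete metric space and let $\D\subset\R^2$ be the unit disc. For a Lipschitz curve $\gamma\colon\Sone\to X$ and $r>0$ we put
\begin{align*}
\Fill(\gamma)&=\inf\{\Area(u)\colon u\in W^{1,2}(\D,X),\ \trace(u)=\gamma\},\\
\delta_X(r)&=\sup\{\Fill(\gamma)\colon \ell(\gamma)\le r\}.
\end{align*}
Throughout, $\Area$ denotes Ivanov's inscribed Riemannian area; see Section~\ref{sec:sobolev}. In Riemannian manifolds and piecewise Riemannian complexes, and more generally in spaces with property (ET) of \cite{LW17}, this is the usual parametrized area. We call $X$ \emph{fillable} if every Lipschitz curve has finite filling area. This qualitative condition takes the place of simple connectivity; for instance, complete simply connected Riemannian manifolds are fillable. For $\kappa\le0$, the Dehn function of the model plane of curvature $\kappa$ is
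\[
\delta_\kappa(r)=\frac{r^2}{2\pi+\sqrt{4\pi^2+|\kappa|r^2}}.
\]
Thus $\delta_0(r)=r^2/4\pi$, and $\delta_\kappa(r)\le r/\sqrt{|\kappa|}$ for $\kappa<0$.

\begin{theorem}\label{thm:band}
There is a universal constant $C$ with the following property. Let $X$ be a complete fillable metric space, let $r_0>0$, and let $\kappa\in[-r_0^{-2},0]$. If
\[
\delta_X(r)\le\delta_\kappa(r)\quad\text{for every $r\in[r_0,4r_0]$},
\]
then $\delta_X(r)\le C\,\delta_\kappa(r)$ for every $r\ge r_0$.
\end{theorem}

Nothing is assumed about the geometry of $X$ below the scale $r_0$, and $X$ need be neither proper nor a length space. For $\kappa=0$, the theorem deduces a quadratic isoperimetric inequality from information on curves of bounded length. The constant $1/4\pi$ cannot be increased, however long the band is. Indeed, for any $\eta>0$ and $K>1$, a sufficiently large multiple of a left-invariant Riemannian metric on the $3$-dimensional Heisenberg group satisfies $\delta_X\le(1+\eta)\delta_0$ on $(0,K]$, and its Dehn function is cubic.

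On a long band, the constant $C$ can be taken close to $1$.

\begin{theorem}\label{thm:sharp}
For every $\eta>0$ there is $K>1$ with the following property. Let $X$ be a complete fillable length space, let $r_0>0$, and let $\kappa\in[-(Kr_0)^{-2},0]$. If
\[
\delta_X(r)\le\delta_\kappa(r)\quad\text{for every $r\in[r_0,Kr_0]$},
\]
then $\delta_X(r)\le(1+\eta)\,\delta_\kappa(r)$ for every $r\ge r_0$.
\end{theorem}

\subsection{Applications}
Our first application is a local and effective version of the sharp criterion for hyperbolicity.

\begin{theorem}\label{thm:hyperbolic}
Let $X$ be a complete fillable geodesic space, let $r_0>0$ and $\varepsilon\in(0,1)$, and suppose that
\[
\delta_X(r)\le\frac{1-\varepsilon}{4\pi}\,r^2\quad\text{for every $r\in[r_0,4r_0]$}.
\]
Then $\delta_X(r)\le Cr_0r/\sqrt\varepsilon$ for $r\ge r_0$, and geodesic triangles in $X$ are $Cr_0/\sqrt\varepsilon$-slim. Here $C$ is a universal constant.
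\end{theorem}

The width of the band does not depend on $\varepsilon$. The hyperbolic plane of curvature $-16\pi^2\varepsilon(1-\varepsilon)^{-2}r_0^{-2}$ shows that the order $r_0/\sqrt\varepsilon$ is optimal as $\varepsilon\to0$.

For closed manifolds we obtain macroscopic versions of two classical consequences of upper bounds on sectional curvature.

\begin{corollary}\label{cor:groups}
Let $X$ be the universal cover of a closed Riemannian manifold $M$. Fix any $r_0>0$ and let $Q$ be the supremum of $4\pi\delta_X(r)/r^2$ over $[r_0,4r_0]$. If $Q<1$, then $\pi_1(M)$ is hyperbolic. If $Q\le1$, then the Dehn function of $\pi_1(M)$ is at most quadratic.
\end{corollary}

Our last application is a coarse Cartan--Hadamard theorem for triangles.

\begin{corollary}\label{cor:triangles}
For every $\eta>0$ there is $K>1$ with the following property. If a complete fillable geodesic space satisfies $\delta_X\le\delta_0$ on $[r_0,Kr_0]$, then every geodesic triangle of perimeter $P\ge Kr_0$ satisfies the $\CAT(0)$ comparison up to the additive error $\eta P$.
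\end{corollary}

\subsection{Outlines of the proofs and additional results}
We parametrize an almost minimal disc almost conformally and compare its area measure $\m$ with a conformal metric $g_0$ of constant curvature $\kappa$. The classical argument, due to Carleman \cite{Car21}, Beckenbach--Rad\'o \cite{BR33} and Ahlfors \cite{Ahl38}, and adapted to metric spaces in \cite{LW18}, applies the maximum principle to the density of $\m$. This uses arbitrarily small circles, about which we know nothing.

Instead we consider the function $p\mapsto\m(B(p,R))$, where the balls are those of $g_0$. In the spirit of Brody's lemma \cite{Bro78}, the radius $R$ is chosen so that the maximum of this function corresponds to the lower end of the band. The key observation is that the convolution of the indicator functions of balls of radii $R$ and $2R$ is \emph{constant} on the ball of radius $R$. It is therefore a positive combination of balls with radii in $[R,3R]$ only. Together with the length--area method, already used in this context in \cite[Section 6.8]{Gro87}, this yields a sub-mean value inequality with no loss in the constant. Hence the maximum is attained near the boundary.

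To control the boundary we attach a collar, as in \cite{Sta21,Cre22,IW26}. For Theorem~\ref{thm:band} the collar is strongly concave, which preserves the isoperimetric inequality and costs a constant factor in length. For Theorem~\ref{thm:sharp} the collar is flat, and it creates errors along the seam. We show that these are small using the stability theorem of \cite{IW26}, and we absorb them into an explicit subharmonic function.

The loss at the boundary is a real phenomenon. We cannot take $C=1$ in Theorem~\ref{thm:band} or $\eta=0$ in Theorem~\ref{thm:sharp}, even asymptotically.

\begin{proposition}\label{prop:example}
For every $K>1$ there is a geodesic space $X$, bi-Lipschitz to a closed half-plane, such that $\delta_X\le\delta_0$ on $[1,K]$ and $\liminf_{r\to\infty}\delta_X(r)/r^2>1/4\pi$.
\end{proposition}

\subsection{Final remarks and structure of the paper}
The results of \cite{Wen08,LW18,SW25,IW26} quoted above hold for the parametrized Hausdorff area. This area lies between $\frac\pi4\Area$ and $\Area$, so our theorems apply to it once the right-hand side of the hypothesis is multiplied by $\pi/4$. No factor is needed under property (ET), and we do not know whether it is needed in general. We also do not know whether the band in Theorem~\ref{thm:hyperbolic} can be replaced by a single scale. By monotonicity of $\delta_X$, a single $r$ with $\delta_X(r)<r^2/64\pi$ does suffice.

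Section~\ref{sec:prelim} collects the results that we use. The maximum principle is proved in Section~\ref{sec:max}, and the collars are constructed in Section~\ref{sec:collar}. Theorems~\ref{thm:band} and~\ref{thm:sharp} are proved in Sections~\ref{sec:band} and~\ref{sec:sharp}. Section~\ref{sec:applications} contains the applications and the example.

\section{Preliminaries}\label{sec:prelim}

\subsection{Model planes}
Let $\kappa\le0$. The inverse of $\delta_\kappa$ is $I_\kappa(v)=\sqrt{4\pi v+|\kappa|v^2}$. The derivative $\delta_\kappa'(r)=r/\sqrt{4\pi^2+|\kappa|r^2}$ is increasing, and $\delta_\kappa(tr)\le t^2\delta_\kappa(r)$ for $t\ge1$. Let $V(\rho)$ be the area of a ball of radius $\rho$ in the model plane. Its circumference is $V'(\rho)=I_\kappa(V(\rho))$. If $|\kappa|R^2\le1/100$, then
\begin{equation}\label{eq:model}
V(3R)\le10V(R)\quad\text{and}\quad 2\pi\rho\le V'(\rho)\le7\rho\quad\text{for $\rho\le8R$}.
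\end{equation}

\subsection{Discs of constant curvature}\label{sec:discs}
Let $(\Sigma,g_0)$ be a compact Riemannian disc with smooth boundary and constant curvature $\kappa\le0$. We write $d_0$ for its distance and $B(p,\rho)$ for its open balls, and we put
\[
\Sigma_\rho=\{p\in\Sigma\colon d_0(p,\partial\Sigma)\ge\rho\}.
\]
Since $\Sigma$ is simply connected, it has a locally isometric developing map to the model plane. For $p\in\Sigma_\rho$, this map sends $B(p,\rho)$ diffeomorphically onto a model ball of radius $\rho$, the inverse being given by the exponential map. By Bol's inequality \cite{BZ88}, the area of $\Sigma$ is at most $\delta_\kappa(\ell(\partial\Sigma))$.

A smooth conformal disc carries a unique conformal metric of curvature $\kappa$ with prescribed smooth values on the boundary. It is obtained by solving the Dirichlet problem for $\Delta h=|\kappa|e^{2h}$.

\subsection{Sobolev discs and filling area}\label{sec:sobolev}
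We use the notation of \cite{LW17,IW26}. A map $u\in W^{1,2}(\D,X)$ has an approximate metric derivative, which is a seminorm, at almost every point. Its maximum on the unit circle is $|\nabla u|$, and $E^2_+(u)=\int_\D|\nabla u|^2$. The Jacobian of a norm is $\pi/|E|$, where $E$ is the ellipse of largest area in its unit ball, and the Jacobian of a degenerate seminorm is $0$; see \cite{Iva08}. The integral of this Jacobian is $\Area(u)$. The Jacobian is at most $|\nabla u|^2$, and it is at least $|\det D(f_1\circ u,f_2\circ u)|$ for all $1$-Lipschitz $f_1,f_2\colon X\to\R$.

We need the metric version of Morrey's $\varepsilon$-conformality lemma.

\begin{theorem}[\cite{FW20}]\label{thm:morrey}
For every $u\in W^{1,2}(\D,X)$ and $\zeta>0$ there is a diffeomorphism $\varphi$ of $\overline\D$ with $E^2_+(u\circ\varphi)\le\Area(u)+\zeta$.
\end{theorem}

Sobolev maps whose traces agree along a common boundary arc can be glued \cite[Theorem 1.12.3]{KS93}. We define $\Fill(c)$ for $c\in W^{1,2}(\Sone,X)$ by the same formula as for Lipschitz curves. The following two facts are standard.

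\begin{lemma}\label{lem:fill}
\leavevmode
\begin{enumerate}
\item Let $c_0,c_1\in W^{1,2}(\Sone,X)$ agree outside finitely many disjoint arcs. Suppose that on each of these arcs $c_i=\alpha\circ\varphi_i$, where $\alpha\colon\R\to X$ is Lipschitz and $\varphi_0,\varphi_1$ are $W^{1,2}$-functions that agree at the end points. Then $\Fill(c_0)=\Fill(c_1)$. In particular, $\Fill(c)\le\delta_X(\ell(c))$ for every $c\in W^{1,2}(\Sone,X)$.
\item Divide a closed disc into finitely many closed Jordan domains, and map each edge of the resulting graph to $X$ by a Lipschitz curve, compatibly at the vertices. Then the filling area of the outer curve is at most the sum of the filling areas of the curves around the domains.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the maps $\alpha\circ((1-t)\varphi_0+t\varphi_1)$ define a Sobolev annulus of area zero between $c_0$ and $c_1$. This applies in particular to a curve and its constant speed parametrization. For two domains, (2) follows from (1) and gluing. In general one removes the domains one at a time in such a way that a disc remains.
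\end{proof}

\subsection{Ultralimits and majorization}
Let $\omega$ be a non-principal ultrafilter on $\mathbb N$. The results of this subsection are not needed for Theorems~\ref{thm:band} and~\ref{thm:hyperbolic}.

\begin{theorem}[\cite{IW26,SW25}]\label{thm:limit}
Let $X_m$ be complete pointed length spaces with $\delta_{X_m}\le(1+\eta_m)\delta_0$ on $[1/N_m,N_m]$, where $\eta_m\to0$ and $N_m\to\infty$. Then the ultralimit $X_\omega$ is $\CAT(0)$.
\end{theorem}

Indeed, \cite[Theorem 7.2]{IW26}, applied on each bounded interval, gives $\delta_{X_\omega}\le\delta_0$. The same bound then holds for the Hausdorff area, and \cite[Theorem A]{SW25} applies.

\begin{theorem}[\cite{Res68}]\label{thm:major}
Let $c$ be a closed rectifiable curve in a $\CAT(\kappa)$ space $Y$, where $\kappa\le0$. Then there are a compact convex set $\Omega$ in the model plane, possibly a segment or a point, and a $1$-Lipschitz map $\Omega\to Y$ that sends the boundary curve of $\Omega$ to $c$ and preserves arc length along it.
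\end{theorem}

\section{A maximum principle at a fixed scale}\label{sec:max}

In this section $(\Sigma,g_0)$ is as in Section~\ref{sec:discs}, and $\m$ is a finite measure on $\Sigma$ with density $\lambda^2$ with respect to the area of $g_0$, where $\lambda\ge0$. For $p\in\Sigma_\rho$ we put
\[
A(p,\rho)=\m(B(p,\rho))\quad\text{and}\quad L(p,\rho)=\int_{\partial B(p,\rho)}\lambda\,ds_{g_0}.
\]
The function $A(p,\cdot)$ is absolutely continuous, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:lengtharea}
L(p,\rho)^2\le V'(\rho)\,\partial_\rho A(p,\rho)\quad\text{for almost every $\rho$}.
\end{equation}

\begin{lemma}\label{lem:mean}
Let $|\kappa|R^2\le1/100$ and $p\in\Sigma_{3R}$, and let $\xi\ge0$ satisfy $A(p,R)-\xi>V(R)$. Suppose that $L(p,\rho)\ge I_\kappa(A(p,\rho)-\xi)$ for almost every $\rho\in(R,3R)$ with $A(p,\rho)\le10A(p,R)$. Then
\[
\frac1{V(2R)}\int_{B(p,2R)}A(q,R)\,dq\ \ge\ A(p,R)-\xi .
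\]
\end{lemma}

\begin{proof}
Put $G=A(p,\cdot)-\xi$ and $\Lambda=G(R)/V(R)>1$. We claim that $G\ge\Lambda V$ on $[R,3R]$. On the initial interval where $A(p,\rho)\le10A(p,R)$, inequality \eqref{eq:lengtharea} gives $V'G'\ge4\pi G+|\kappa|G^2$. Since $(V')^2=4\pi V+|\kappa|V^2$, it follows that
\[
\Big(\frac GV\Big)'\ge\frac{|\kappa|\,G\,(G-V)}{V\,V'}
\]
almost everywhere on this interval. Hence $G/V$, which starts above $1$, is non-decreasing there. Beyond this interval we have $G\ge10G(R)\ge\Lambda V(3R)$ by \eqref{eq:model}. This proves the claim.

Let $k(\rho)$ be the area of the intersection of two model balls of radii $R$ and $2R$ whose centers are at distance $\rho$. The function $k$ is Lipschitz and non-increasing. It is constant on $[0,R]$ and vanishes on $[3R,\infty)$. By Fubini's theorem,
\[
\int_{B(p,2R)}A(q,R)\,dq=\int_\Sigma k(d_0(p,z))\,d\m(z)=\int_R^{3R}-k'(\rho)\,A(p,\rho)\,d\rho .
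\]
The same identity for $\lambda=1$ reads $V(R)V(2R)=\int_R^{3R}-k'V\,d\rho$. As $A(p,\cdot)\ge\Lambda V$ on $[R,3R]$, the integral above is at least $\Lambda V(R)V(2R)$.
\end{proof}

The next proposition is the analytic core of both theorems. The number $\zeta_0$ will account for the lack of exact minimality, and the function $U$ for errors along the seam of a collar.

\begin{proposition}\label{prop:max}
Let $\kappa\le0$ and $R_0,v,s,M>0$ satisfy $|\kappa|R_0^2\le1/100$ and $V(R_0)<v-2s$. There is $\zeta_0\in(0,s/2)$, depending only on these numbers, for which the following holds. Suppose that $\ell(\partial\Sigma)\le M$ and $\m(\Sigma)\le M$. Let $U\colon\Sigma\to[0,s/2]$ be continuous and subharmonic, and let $\nu$ be the measure $\Delta U$. Assume the following.
\begin{enumerate}
\item[(a)] $\lambda^2V(R_0)<v-s$ almost everywhere on $\Sigma\setminus\Sigma_{9R_0}$.
\item[(b)] Whenever $p\in\Sigma_{8R_0}$, $R\le R_0$ and $A(p,R)\ge v-s$, we have $L(p,\rho)\ge1$ for almost every $\rho\in(R,R_0)$. Moreover, there is $\xi\in[0,s]$ with
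\[
\xi\le\zeta_0+10^{-3}\,\nu(B(p,4R))
\]
such that $L(p,\rho)\ge I_\kappa(A(p,\rho)-\xi)$ for almost every $\rho\in(R,3R)$ with $A(p,\rho)\le10v$.
\end{enumerate}
Then
\[
\m(\Sigma_{7R_0})\le\frac v{V(R_0)}\,\delta_\kappa(\ell(\partial\Sigma)).
\]
\end{proposition}

\begin{proof}
Let $\Psi$ be the pull-back under the developing map of the squared distance from the image of a point of $\partial\Sigma$. Then $\Delta\Psi\ge4$. We have $\Psi\le M^2$ on $\partial\Sigma$, and hence on $\Sigma$. The function $\widetilde U=U+s\Psi/(2M^2)$ takes values in $[0,s]$, and we put $\widetilde\nu=\Delta\widetilde U$. Choose $\zeta_0\in(0,s/2)$ with
\[
\zeta_0<10^{-3}\cdot\frac{2s}{M^2}\cdot\pi\big(R_0e^{-7M}\big)^2 .
\]
For $R\in(0,R_0]$ and $p\in\Sigma_{6R}$, let $P(p,R)$ be the average of $\widetilde U$ over $B(p,6R)$, and put
\[
\Phi(p,R)=A(p,R)+P(p,R).
\]
The function $\Phi$ is continuous. We claim that $\Phi<v$.

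Suppose not. Since $A(p,R)\to0$ uniformly as $R\to0$ and $P\le s<v$, the set $\{\Phi\ge v\}$ is compact. Choose a point $(p,R)$ in it with minimal $R$. By continuity, $\Phi(\cdot,R)\le v$ on $\Sigma_{6R}$. Thus $p$ is a maximum point of $\Phi(\cdot,R)$, and $v-s\le A(p,R)\le v$. By (a) we have $p\in\Sigma_{8R_0}$, so that $B(p,2R)\subset\Sigma_{6R}$ and (b) applies. From \eqref{eq:lengtharea} and \eqref{eq:model} we obtain
\[
M\ge\int_R^{R_0}\frac{d\rho}{7\rho},\quad\text{that is,}\quad R\ge R_0e^{-7M}.
\]
By the choice of $\zeta_0$, the number $\xi$ from (b) therefore satisfies
\begin{equation}\label{eq:xi}
\xi<10^{-3}\,\widetilde\nu(B(p,4R)).
\end{equation}

In the model plane, averaging over balls of a fixed radius commutes with the Laplacian. Hence, for $q\in B(p,2R)$,
\[
\Delta P(q,R)=\frac{\widetilde\nu(B(q,6R))}{V(6R)}\ge\frac{\widetilde\nu(B(p,4R))}{126R^2}=:b .
\]
On $B(p,2R)$ the function $d_0(p,\cdot)^2$ has Laplacian at most $5$ and average at least $2R^2$. So $P(\cdot,R)-b\,d_0(p,\cdot)^2/5$ is subharmonic there, and the average of $P(\cdot,R)$ over $B(p,2R)$ is at least
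\[
P(p,R)+\tfrac25bR^2\ge P(p,R)+10^{-3}\,\widetilde\nu(B(p,4R)).
\]
Since $A(p,R)-\xi\ge v-2s>V(R)$, Lemma~\ref{lem:mean} shows that the average of $A(\cdot,R)$ over the same ball is at least $A(p,R)-\xi$. In view of \eqref{eq:xi}, the average of $\Phi(\cdot,R)$ exceeds its maximum. This contradiction proves the claim.

In particular, $A(\cdot,R_0)<v$ on $\Sigma_{6R_0}$. Fubini's theorem and Bol's inequality give
\[
V(R_0)\,\m(\Sigma_{7R_0})\le\int_{\Sigma_{6R_0}}A(q,R_0)\,dq\le v\,\delta_\kappa(\ell(\partial\Sigma)).\qedhere
\]
\end{proof}

\section{Almost minimal discs with collars}\label{sec:collar}

\subsection{The construction}
Let $X$ be a complete metric space and let $\gamma\colon\R/\ell\Z\to X$ be a unit speed curve with $F=\Fill(\gamma)<\infty$. The construction depends on parameters
\[
\kappa\le0,\qquad T>0,\qquad a\in\{0,1/T\},\qquad\zeta\in(0,1),
\]
and we assume that $\ell\ge4T$ and $|\kappa|T^2\le1$.

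By Theorem~\ref{thm:morrey}, there are $u\in W^{1,2}(\D,X)$ and a diffeomorphism $\psi\colon\Sone\to\R/\ell\Z$ with
\[
\trace(u)=\gamma\circ\psi\quad\text{and}\quad F\le\Area(u)\le E^2_+(u)\le F+\zeta .
\]
Equip the cylinder $(\R/\ell\Z)\times[0,2T]$, with coordinates $(x,y)$, with the metric
\[
g=e^{2ay}dx^2+dy^2,
\]
and glue its boundary circle $\{y=0\}$ to $\overline\D$ by means of $\psi$. We call this circle the \emph{seam}. By conformal welding for smooth diffeomorphisms \cite{Kir87}, the result is a smooth conformal disc $\Sigma^+$ in which both closed pieces are smoothly and conformally embedded. Put
\[
Z=\{0\le y\le T\}\quad\text{and}\quad\Sigma=\overline\D\cup Z .
\]
Let $\bar u\in W^{1,2}(\Sigma,X)$ be equal to $u$ on $\D$ and to $\gamma(x)$ on $Z$. It has area zero on $Z$. Let $\m$ be the measure $|\nabla u|^2\,dz$ on $\D$ and the area measure of $g$ on $Z$. Finally, let $g_0$ be the conformal metric of curvature $\kappa$ on $\Sigma$ that agrees with $g$ along $\partial\Sigma$.

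We define $\lambda$, $A$ and $L$ as in Section~\ref{sec:max}. Then $g=\lambda^2g_0$ on $Z$, and the metric derivative of $\bar u$ is at most $\lambda$ times the norm of $g_0$. Moreover,
\begin{equation}\label{eq:sizes}
F\le\m(\D),\qquad\m(\Sigma)\le F+1+3\ell T,\qquad\ell(\partial\Sigma)=e^{aT}\ell .
\end{equation}
The surface $(\Sigma,g_0)$ depends on $\zeta$, but the bounds in \eqref{eq:sizes} do not.

\subsection{The boundary layer}

\begin{lemma}\label{lem:layer}
There is a universal constant $H\ge1$ such that $\lambda^2\le H$ on the band $\{T/2\le y\le T\}$. Consequently, every point $q$ with $d_0(q,\partial\Sigma)\le T/(2\sqrt H)$ lies in this band and satisfies $T-y(q)\le\sqrt H\,d_0(q,\partial\Sigma)$. If $a=0$, then
\[
\log\lambda^2\le(2\log H+1)\,\frac{T-y}{T}\quad\text{on the band}.
\]
\end{lemma}

\begin{proof}
Let $g_P$ be the complete conformal metric of curvature $-1$ on the interior of $\Sigma^+$. On the cylinder we use the conformal coordinate $z=x+i\tau(y)$, where $\tau(y)=\int_0^ye^{-at}\,dt$. Then $g=e^{2ay}|dz|^2$ with $1\le e^{ay}\le e^2$. Below, $c_1$ and $c_2$ denote positive universal constants.

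Every point of $\partial\Sigma$ is the center of an embedded coordinate disc in $\Sigma^+$ of radius comparable to $T$. By the Schwarz lemma, there is $c_1\le1$ such that $c_1T^2g_P\le g=g_0$ along $\partial\Sigma$. The curvature of $c_1T^2g_P$ is at most $-T^{-2}\le\kappa$. Hence $\log(c_1T^2g_P/g_0)$ is subharmonic where it is positive, and the maximum principle gives
\[
c_1T^2g_P\le g_0\quad\text{on $\Sigma$}.
\]

Now let $p$ lie in the band, and let $\varphi\colon\Sigma^+\to\overline\D$ be a conformal map with $\varphi(p)=0$. By reflection in $\{y=2T\}$, the map $\varphi$ extends to an injective meromorphic function on the doubled cylinder, whose only pole is the mirror image of $p$. Thus $\varphi$ is holomorphic and injective on the rectangle
\[
\{|x-x(p)|<T,\ 0<\tau<2\tau(2T)-\tau(T)\}.
\]
This rectangle has diameter comparable to $T$. It contains $p$ and the point $q\in\partial\Sigma^+$ with $x(q)=x(p)$, both at distance comparable to $T$ from its boundary. Since $|\varphi(q)-\varphi(p)|=1$, Koebe's distortion theorem gives $|\varphi'(p)|\ge c_2/T$. At $p$ we have $g_P=4|\varphi'(p)|^2|dz|^2$. Altogether, $g\le Hg_0$ on the band for a universal $H\ge1$. The second assertion follows by comparing the lengths of curves that start on $\partial\Sigma$.

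Finally, let $a=0$ and $f=\log\lambda^2$. Then $\Delta_gf=2\kappa e^{-f}$, which is at least $-2|\kappa|$ where $f>0$. The function
\[
b=2\log H\cdot\frac{T-y}T+|\kappa|(T-y)(y-T/2)
\]
is non-negative on the band, satisfies $\Delta_gb=-2|\kappa|$, and dominates $f$ on both boundary circles of the band. So $f-b$ is subharmonic where it is positive, and hence $f\le b$. As $|\kappa|T^2\le1$, this proves the last assertion.
\end{proof}

\subsection{Round circles}
Put $W(y)=\int_0^ye^{at}\,dt$.

\begin{lemma}\label{lem:circles}
Let $p\in\Sigma$. For almost every $\rho<d_0(p,\partial\Sigma)$, the boundary of $B=B(p,\rho)$ is transversal to the seam, and $\bar u$ restricts to a $W^{1,2}$-curve $c$ on $\partial B$. Moreover,
\begin{align}
\ell(c)&\le L(p,\rho)-\int_{\partial B\cap Z}\big(ds_g-|dx|\big),\label{eq:length}\\
\m(B\cap\D)&\le\Fill(c)+\zeta,\label{eq:inner}\\
\m(B\cap Z)&=\Big|\int_{\partial B\cap Z}W(y)\,dx\Big|.\label{eq:outer}
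\end{align}
\end{lemma}

\begin{proof}
Transversality follows from Sard's theorem. For almost every $\rho$, the restriction $c$ is a $W^{1,2}$-curve, it is the trace of $\bar u|_B$, and its speed with respect to $ds_{g_0}$ is at most $\lambda$. On $Z$ its length element is $|dx|$, whereas $\lambda\,ds_{g_0}=ds_g$. This gives \eqref{eq:length}.

If we replace $\bar u|_B$ by any Sobolev disc with trace $c$, we obtain a filling of $\gamma$. Hence
\[
\Area(\bar u|_B)\le\Fill(c)+\Area(u)-F .
\]
Since the Jacobian of $u$ is at most $|\nabla u|^2$, we also have
\[
\m(B\cap\D)-\Area(\bar u|_B)\le E^2_+(u)-\Area(u).
\]
Adding the two inequalities gives \eqref{eq:inner}. Equation \eqref{eq:outer} is Stokes' theorem on $B\cap Z$, because $W$ vanishes on the seam.
\end{proof}

\section{Proof of Theorem~\ref{thm:band}}\label{sec:band}

After rescaling we may assume that $r_0=1$ and $\kappa\in[-1,0]$. Let $\gamma$ be a unit speed closed curve of length $\ell$. If $\ell\le4$, then $\Fill(\gamma)\le\delta_\kappa(\max\{\ell,1\})$ by assumption. So let $\ell>4$. We apply the construction of Section~\ref{sec:collar} with $T=1/100$ and $a=100$. The parameter $\zeta$ is chosen below.

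We first show that the collar preserves the isoperimetric inequality, in the sense that
\begin{equation}\label{eq:bandineq}
A(p,\rho)-\zeta\le\delta_\kappa\big(\max\{L(p,\rho),1.1\}\big)\quad\text{if $L(p,\rho)\le4$},
\end{equation}
for every $p$ and almost every $\rho$. Write $L=L(p,\rho)$, and let $L'\le L$ be the right-hand side of \eqref{eq:length}. Since $W=(e^{ay}-1)/a$ and $e^{ay}|dx|\le ds_g$, equation \eqref{eq:outer} gives $\m(B\cap Z)\le(L-L')/100$. By \eqref{eq:inner} and Lemma~\ref{lem:fill},
\[
A(p,\rho)-\zeta\le\delta_\kappa(\max\{L',1\})+\frac{L-L'}{100}.
\]
We have $\delta_\kappa'\ge1/7$ on $[1,\infty)$. If $L'\ge1$, the right-hand side is therefore at most $\delta_\kappa(L)$. If $L'<1$, put $L''=\max\{L,1.1\}$. Then the right-hand side is at most
\[
\delta_\kappa(1)+\frac{L''}{100}\le\delta_\kappa(1)+\frac{L''-1}7\le\delta_\kappa(L'').
\]
This proves \eqref{eq:bandineq}.

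We now apply Proposition~\ref{prop:max} with $v=0.11$, $s=0.005$ and $U=0$. Let $R_0$ be a universal constant with $9R_0\le T/(2\sqrt H)$ and $4HR_0^2<0.1$. Let $M$ be the larger of the two upper bounds in \eqref{eq:sizes}, and take $\zeta=\zeta_0$. Since $V(R_0)\le4R_0^2$, we have $HV(R_0)<v-2s$. Thus condition (a) holds by Lemma~\ref{lem:layer}, and the same lemma shows that $\D\subset\Sigma_{7R_0}$.

To verify (b), observe that
\[
\delta_\kappa(1.1)\le\frac{1.21}{4\pi}<0.1=v-2s\quad\text{and}\quad\delta_\kappa(4)\ge\frac{16}{2\pi+\sqrt{4\pi^2+16}}>1.1=10v .
\]
Let $A(p,\rho)\ge v-s$. If $L(p,\rho)\le4$, then \eqref{eq:bandineq} forces $L(p,\rho)>1.1$ and $L(p,\rho)\ge I_\kappa(A(p,\rho)-\zeta)$. If $L(p,\rho)>4$ and $A(p,\rho)\le10v$, the latter inequality holds because $I_\kappa(10v)<4$. So (b) holds with $\xi=\zeta$.

By Proposition~\ref{prop:max} and \eqref{eq:sizes},
\[
\Fill(\gamma)\le\m(\D)\le\frac v{\pi R_0^2}\,\delta_\kappa(e\ell)\le\frac{e^2v}{\pi R_0^2}\,\delta_\kappa(\ell).
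\]
This proves Theorem~\ref{thm:band}.\qed

\section{Proof of Theorem~\ref{thm:sharp}}\label{sec:sharp}

\subsection{Flat collars along almost geodesics}
Gluing a flat half-plane to a $\CAT(0)$ space along a geodesic preserves the Euclidean isoperimetric inequality. We need an approximate version of this fact. The last step of its proof lifts a disc from an ultralimit, following the idea of \cite[Theorem 5.1]{Wen19}; see also \cite{Sta26}.

\begin{lemma}\label{lem:dido}
For every $\theta>0$ there is $N>30$ with the following property. Let $X$ be a complete length space with $\delta_X\le\delta_0$ on $[1/N,N]$. In the construction of Section~\ref{sec:collar}, let $a=0$ and $\ell\ge N$, and suppose that
\begin{equation}\label{eq:almostgeod}
d(\gamma(x),\gamma(x'))\ge|x-x'|-1/N\quad\text{for all $x,x'\in\R$ with $|x-x'|\le30$}.
\end{equation}
Then, for every $p$ and almost every $\rho$ with $L(p,\rho)\le30$,
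\[
A(p,\rho)\le\delta_0(L(p,\rho))+\theta+\zeta .
\]
\end{lemma}

\begin{proof}
Let $B$ and $c$ be as in Lemma~\ref{lem:circles}, and write $L=L(p,\rho)$. If $\partial B$ lies in $Z$, then it does not wind around $Z$, since $\ell>30$. In this case $B\subset Z$, and the claim is the planar isoperimetric inequality. Otherwise $\partial B\cap Z$ consists of finitely many arcs $\sigma_j$ with end points on the seam. We lift them to the half-plane $\{y\ge0\}$. Let $L_j$ be the length of $\sigma_j$, let $b_j$ be the distance between its end points, and put $S_j=|\int_{\sigma_j}y\,dx|\le L_j^2$.

In the curve $c$, replace the piece corresponding to $\sigma_j$ by the arc of $\gamma$ of length $b_j$ between the same parameters, for every $j$. Let $\tilde c$ be the constant speed parametrization of the result. By Lemma~\ref{lem:fill} and \eqref{eq:length},
\[
\Fill(\tilde c)=\Fill(c)\quad\text{and}\quad\ell(\tilde c)+\sum_j(L_j-b_j)\le L .
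\]
The arcs with $L_j<\theta/60$ contribute at most $\theta/2$ to $\sum S_j$. We label the remaining ones $\sigma_1,\dots,\sigma_k$, where $k\le1800/\theta$, and we call the corresponding arcs of $\tilde c$ \emph{marked}. By \eqref{eq:inner} and \eqref{eq:outer}, it suffices to prove that
\begin{equation}\label{eq:dido}
\Fill(\tilde c)+\sum_{j=1}^kS_j\le\delta_0(L)+\theta/2 .
\end{equation}

Suppose that for every large integer $m$ there is a counterexample to \eqref{eq:dido} with $N=m$. We attach the index $m$ to its data. After passing to a subsequence, we may assume that $k$ does not depend on $m$. Choose $h>0$ with $(30/h+2k+1)h^2<\theta/2$. Divide $\tilde c_m$ into arcs of length at most $h$ by points $x_{m,1},\dots,x_{m,n}$, listed in cyclic order, which include the end points of the marked arcs. We can do this with $n\le30/h+2k+1$. After passing to a further subsequence, neither $n$ nor the indices of these end points depend on $m$.

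The ultralimit $X_\omega$ of the spaces $(X_m,x_{m,1})$ is $\CAT(0)$ by Theorem~\ref{thm:limit}. Put $x_i=\lim_\omega x_{m,i}$. Apply Theorem~\ref{thm:major} to the geodesic polygon with vertices $x_1,\dots,x_n$. We obtain a convex polygon $\Omega\subset\R^2$, a $1$-Lipschitz map $f\colon\Omega\to X_\omega$, and points $q_1,\dots,q_n$ in cyclic order on $\partial\Omega$ with $f(q_i)=x_i$.

The part of $\partial\Omega$ that corresponds to the $j$-th marked arc has length at most $\lim_\omega b_{m,j}$. By \eqref{eq:almostgeod}, its end points are at least this far apart. It is therefore a straight segment of exactly this length. Replace it by a congruent copy of $\sigma_{m,j}$, extended by a segment whose length tends to $0$ along $\omega$. After a reflection, if necessary, this increases the enclosed signed area by $S_{m,j}$, up to an error that tends to $0$. The planar isoperimetric inequality for the resulting closed curves gives
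\begin{equation}\label{eq:planar}
|\Omega|+\sum_{j=1}^k\lim\nolimits_\omega S_{m,j}\le\lim\nolimits_\omega\delta_0(L_m).
\end{equation}
To reach a contradiction, it remains to show that
\begin{equation}\label{eq:lift}
\lim\nolimits_\omega\Fill(\tilde c_m)\le|\Omega|+nh^2 .
\end{equation}

Let $t>0$ be small, and let $\Omega'$ be the closed $t$-neighbourhood of $\Omega$. We extend $f$ to a $1$-Lipschitz map on $\Omega'$ using the nearest point projection. Choose distinct points $q_i'\in\partial\Omega'$ in cyclic order with $|q_i'-q_i|\le2t$, such that the arcs between consecutive ones have length at most $h+10t$.

Divide $\Omega'$ into finitely many closed Jordan domains whose perimeters $P_\alpha$ satisfy $\sum_\alpha\delta_0(P_\alpha)\le|\Omega'|+t$. To do so, take finitely many disjoint closed round discs in the interior of $\Omega'$ that cover all but a small area $\beta$, and cut the remainder by a generic square grid of small mesh $h'$. The round discs contribute their area to the sum. The full squares contribute at most $2\beta$. The remaining pieces are $O(1/h')$ in number and have perimeter $O(h')$, so they contribute $O(h')$. We include the points $q_i'$ among the vertices of this division.

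For each vertex $q$, choose a sequence of points in $X_m$ that represents $f(q)$. For each edge, join the points that belong to its ends by a Lipschitz curve in $X_m$ whose length exceeds their distance by at most $1/m$. In the same way, join $x_{m,i}$ to the point that belongs to $q_i'$. Together with $\tilde c_m$, these curves define a map as in Lemma~\ref{lem:fill}(2). The curve around a domain of $\Omega'$ has limiting length at most $P_\alpha$. The curves around the $n$ additional domains along $\tilde c_m$ have limiting length at most $2h+14t$. Since $\delta_{X_m}(r)\le\delta_0(\max\{r,1/m\})$ for $r\le m$, we obtain
\[
\lim\nolimits_\omega\Fill(\tilde c_m)\le|\Omega'|+t+n\,\delta_0(2h+14t).
\]
Letting $t\to0$ gives \eqref{eq:lift}. As $nh^2<\theta/2$, inequalities \eqref{eq:planar} and \eqref{eq:lift} contradict the failure of \eqref{eq:dido}.
\end{proof}

\subsection{The choice of constants}
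We may assume that $\eta\le1/10$. Put $s=\eta$, and choose $T\ge18\sqrt H$ so large that
\begin{equation}\label{eq:T}
\exp\big(9\sqrt H\,(2\log H+1)/T\big)\le1+\eta/2 .
\end{equation}
Next, put
\[
\alpha=\tfrac38\,s\,T^{-3/2},\qquad t=(10^{-3}\alpha)^2,\qquad\theta=\frac{10^{-3}\,\alpha\,t^2}{60\sqrt T}.
\]
Note that $t<1$ and $2\theta<s/2$. Let $N$ be given by Lemma~\ref{lem:dido}. Choose $n\ge\max\{10^4N,4T\}$ so large that $\delta_0-\delta_\kappa\le\theta$ on $[0,30]$ whenever $|\kappa|\le n^{-2}$.

We prove the theorem with $K=n^2$. After rescaling, we may assume that the band is $[1/n,n]$ and that $|\kappa|\le n^{-2}$.

\subsection{A shortest counterexample}
Call a Lipschitz curve $\gamma$ \emph{bad} if $\ell(\gamma)>n$ and $\Fill(\gamma)>(1+\eta)\delta_\kappa(\ell(\gamma))$. If there are no bad curves, the theorem holds. Suppose that there are, and let $\ell_*\ge n$ be the infimum of their lengths. Let $\gamma$ be a bad unit speed curve of length $\ell<\ell_*+1/n$. We claim that $\gamma$ satisfies \eqref{eq:almostgeod}.

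Consider an arc of $\gamma$ of length at most $30$, and let $2\sigma$ be the difference between its length and the distance between its end points. We may assume that $\sigma>1/n$. Join the end points by a Lipschitz curve that is shorter than the arc by at least $\sigma$. This cuts $\gamma$ into two closed curves, of lengths at most $60$ and at most $\ell-\sigma<\ell_*$, respectively. The second one is not bad, so Lemma~\ref{lem:fill}(2) gives
\[
(1+\eta)\,\delta_\kappa(\ell)<\Fill(\gamma)\le\delta_\kappa(60)+(1+\eta)\,\delta_\kappa(\ell-\sigma).
\]
We have $\delta_\kappa(60)\le300$, and $\delta_\kappa'\ge n/13$ on $[n/2,\infty)$. Hence $2\sigma\le7800/n\le1/N$, as claimed.

\subsection{Conclusion of the proof}
We apply the construction of Section~\ref{sec:collar} to $\gamma$, with $a=0$ and with $T$ as above. We will use Proposition~\ref{prop:max} with
\[
R_0=1,\qquad v=(1+\eta)V(1),\qquad s=\eta,
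\]
with $M$ the larger of the upper bounds in \eqref{eq:sizes}, and with $\zeta=\zeta_0$. Since $\pi\le V(1)\le3.5$, we have $v-2s>V(1)$ and $10v\le40$. Define
\[
U=0\quad\text{on $\D$}\qquad\text{and}\qquad U=\tfrac43\,\alpha\,y^{3/2}\quad\text{on $Z$}.
\]
This function takes values in $[0,s/2]$. Its gradient vanishes along the seam, so it is subharmonic on $\Sigma$, with
\[
\nu=\Delta U=\alpha\,y^{-1/2}\,\m|_Z .
\]

By Lemma~\ref{lem:layer} and \eqref{eq:T}, we have $\D\subset\Sigma_7$, and $\lambda^2\le1+\eta/2$ outside $\Sigma_9$. Since $V(1)>2$, this gives (a).

To verify (b), let $p\in\Sigma_8$ and $R\le1$ satisfy $A(p,R)\ge v-s>\pi$. Lemma~\ref{lem:dido} shows that $L(p,\rho)\ge1$ for almost every $\rho\in(R,8)$. Put
\[
\xi=\zeta+\min\{\m(B(p,3R)\cap Z),\,2\theta\}\le s .
\]
Consider $\rho\in(R,3R)$ as in Lemma~\ref{lem:circles} with $A(p,\rho)\le10v$, and write $L=L(p,\rho)$. If $L>30$, then $L\ge I_\kappa(40)\ge I_\kappa(A(p,\rho)-\xi)$. If $1\le L\le30$, then \eqref{eq:length} and \eqref{eq:inner} give
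\[
A(p,\rho)\le\delta_\kappa(L)+\zeta+\m(B(p,3R)\cap Z),
\]
while Lemma~\ref{lem:dido} and the choice of $n$ give
\[
A(p,\rho)\le\delta_\kappa(L)+\zeta+2\theta .
\]
So again $L\ge I_\kappa(A(p,\rho)-\xi)$. It remains to prove that
\begin{equation}\label{eq:absorb}
\min\{\m(B(p,3R)\cap Z),\,2\theta\}\le10^{-3}\,\nu(B(p,4R)).
\end{equation}

If $B(p,3R)\cap Z\subset\{y\le t\}$, then
\[
\m(B(p,3R)\cap Z)\le\frac{\sqrt t}\alpha\,\nu(B(p,3R))=10^{-3}\,\nu(B(p,3R)),
\]
and \eqref{eq:absorb} holds. Otherwise $B(p,3R)$ contains a point with $y>t$. We claim that in this case
\begin{equation}\label{eq:deep}
\m(B(p,4R)\cap Z)\ge t^2/30 .
\end{equation}
This is clear if $B(p,R)\subset Z$, because $A(p,R)>\pi$. So assume that $B(p,R)\not\subset Z$, and let $\rho\in(3R,4R)$. The circle $\partial B(p,\rho)$ crosses the vertical segment from the given point to $\partial\Sigma$, and thus contains a point with $y>t$. It does not bound a disc in $Z$, so it either meets the seam or winds around $Z$. In both cases its part in $Z$ has $g$-length at least $t$. Applying \eqref{eq:lengtharea} to $\m|_Z$ and using \eqref{eq:model}, we get
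\[
\m(B(p,4R)\cap Z)\ge\int_{3R}^{4R}\frac{t^2}{7\rho}\,d\rho\ge\frac{t^2}{30}.
\]
This proves \eqref{eq:deep}. Since $\nu\ge\alpha T^{-1/2}\m|_Z$, the choice of $\theta$ now yields $2\theta\le10^{-3}\nu(B(p,4R))$. Hence \eqref{eq:absorb}, and with it (b), holds.

As $\ell(\partial\Sigma)=\ell$, Proposition~\ref{prop:max} gives
\[
\Fill(\gamma)\le\m(\D)\le(1+\eta)\,\delta_\kappa(\ell).
\]
This contradicts the choice of $\gamma$ and proves Theorem~\ref{thm:sharp}.\qed

\section{Applications}\label{sec:applications}

\subsection{Gromov hyperbolicity}

\begin{proof}[Proof of Theorem~\ref{thm:hyperbolic}]
Put $\kappa=-\varepsilon/r_0^2$. For $r\le4r_0$ we have
\[
\delta_\kappa(r)\ge\Big(1-\frac{|\kappa|r^2}{16\pi^2}\Big)\delta_0(r)\ge(1-\varepsilon)\,\delta_0(r).
\]
Theorem~\ref{thm:band} therefore gives $\delta_X(r)\le\Lambda r$ for $r\ge r_0$, where $\Lambda=Cr_0/\sqrt\varepsilon$.

The passage to slim triangles is standard, and we include it to keep track of the constant. Given a geodesic triangle with vertices $x,y,z$, let $D>0$ be the largest distance from a point of one side to the union of the other two. Say it is attained at $p\in[x,y]$. Let $q_-\in[x,p]$ and $q_+\in[p,y]$ be the points at distance $2D$ from $p$, or the end points if these are closer. Let $q_\pm'$ be nearest points to $q_\pm$ on $[x,z]\cup[z,y]$. We construct a path from $q_-$ to $q_+$ that avoids the open ball $B(p,D)$, beginning with $[q_-,q_-']$.

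If $q_-'$ and $q_+'$ lie on a common side, we follow this side to $q_+'$ and then go to $q_+$. Otherwise we follow the side containing $q_-'$, in the direction of the path from $x$ through $z$ to $y$, for length $10D$ or until the side ends. Call the point reached $w$. It is within distance $D$ of the side containing $q_+'$ or of $[x,y]$. In the first case we pass to that side and finish as before. In the second case, comparing distances to $x$ if $q_-'\in[x,z]$, and to $y$ otherwise, shows that $w$ is within distance $D$ of $[q_+,y]$. We then pass to this segment and follow it to $q_+$.

Together with $[q_-,q_+]$, we obtain a closed curve $c$ of length at most $200D$ that meets $B(p,D)$ only in the segment of $[x,y]$ of length $2D$ centered at $p$. Let $f_1=\max\{D-d(p,\cdot),0\}$ and $f_2=d(x,\cdot)$. Then $|\int_cf_1\,df_2|=D^2$. By Stokes' theorem and Section~\ref{sec:sobolev}, this integral is at most $\Fill(c)$. Hence either $200D<r_0$ or $D^2\le200\Lambda D$.
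\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
The space $X$ is complete, geodesic and fillable, and it is quasi-isometric to $\pi_1(M)$. Moreover, $\delta_X$ is equivalent to the Dehn function of $\pi_1(M)$; see \cite{LWY20}. The two assertions follow from Theorem~\ref{thm:hyperbolic} and from Theorem~\ref{thm:band} with $\kappa=0$, respectively.
\end{proof}

\subsection{Comparison geometry}

\begin{proof}[Proof of Corollary~\ref{cor:triangles}]
Suppose that the statement fails for some $\eta$ and for a sequence $K_m\to\infty$. Rescale the counterexamples $X_m$ so that the offending triangles have perimeter $1$, and take a vertex as base point. By Theorem~\ref{thm:sharp}, we have $\delta_{X_m}\le(1+\eta_m)\delta_0$ on $[1/K_m,\infty)$ for some $\eta_m\to0$. The ultralimit is $\CAT(0)$ by Theorem~\ref{thm:limit}. But the limit triangle violates the $\CAT(0)$ comparison by at least $\eta$.
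\end{proof}

\subsection{The loss at the boundary}

\begin{proof}[Proof of Proposition~\ref{prop:example}]
Let $k>0$ be small. On the half-plane $\{y\ge0\}$ consider the metric
\[
g=w(y)^2dx^2+dy^2,\qquad w(y)=1+k\max\{2K-y,0\}^2 .
\]
Since $w$ is convex, this metric is $\CAT(0)$; see \cite{AB04}. Its curvature is at most $-k$ for $y<2K$, so balls of radius $K$ centered on the boundary are $\CAT(-k)$. Let $X$ be the length space obtained by changing the length element along the line $\{y=0\}$ to $(1-k)|dx|$. The identity from $g$ to $X$ is $1$-Lipschitz, and both metrics are $(1+O(k))$-bi-Lipschitz to the Euclidean one. Here and below, implicit constants depend only on $K$.

Let $r\in[1,K]$ and let $c$ be a closed Lipschitz curve of length at most $r$ in $X$. We show that $\Fill(c)\le\delta_0(r)$. If $c$ misses the boundary line, this follows from Theorem~\ref{thm:major}. Otherwise, let $S$ be the Euclidean length of the part of $c$ in this line. The $g$-length of $c$ is at most $r+O(kS)$, and $c$ lies in a $\CAT(-k)$ ball. By Theorem~\ref{thm:major},
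\[
\Fill(c)\le\delta_{-k}(r+O(kS))\le\delta_0(r)+O(kS)-c_0k
\]
for a universal $c_0>0$. This settles the case $S\le S_0$, where $S_0>0$ depends only on $K$.

If $S>S_0$, parametrize $c$ by Euclidean arc length, denote its Euclidean length by $l$, and fill it by the Euclidean cone from its barycenter. By Wirtinger's inequality, the cone has Euclidean area at most $\delta_0(l)$, and near equality forces $c'$ to be $L^2$-close to the velocity of a round circle. As $c'$ is horizontal on a set of measure at least $S_0$, the Euclidean area is at most $\delta_0(l)-c_1$, where $c_1>0$ depends only on $K$. For small $k$, this gain exceeds the error $O(k)$ made in passing to $X$.

Finally, fix a small angle $\phi$. Consider a Euclidean disc of large radius $\rho$ from which the line $\{y=0\}$ cuts off a small cap along a chord of length $2\rho\sin\phi$. The boundary of the part in $X$ has length
\[
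2\rho\big(\pi-\phi+(1-k)\sin\phi\big)+O_\phi(1)\le2\rho(\pi-k\sin\phi)+O_\phi(1).
\]
By a degree argument, its filling area is at least the enclosed Euclidean area, which is $\rho^2(\pi-O(\phi^3))$. If $\phi^2$ is small compared to $k$, it follows that $\liminf_{r\to\infty}\delta_X(r)/r^2>1/4\pi$.
\end{proof}

\end{document}
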